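# Homological blocks from nested Hilbert schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every negative definite plumbed rational homology sphere $Y$ and every $N\ge 2$ we attach a sequence of projective varieties whose homeomorphism types are invariants of $Y$. They parametrize chains of $N$ ideal sheaves on a resolved surface singularity. We prove that the generating series of their weight polynomials is the refined ${\rm SU}(N)$ Chern–Simons sum of the plumbing graph. After an explicit normalization, the generating series of their Euler characteristics has the Witten–Reshetikhin–Turaev invariants of $-Y$, at all levels, as radial limits. Their cohomology thus gives a categorification of the kind proposed by Gukov, Pei, Putrov and Vafa. When a curve is inserted, the same count gives every colored $\mathfrak{sl}_N$ polynomial of every algebraic link. The main tool is a blow-up formula for weight polynomials of nested Hilbert schemes.

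## 1 Introduction

Gukov, Putrov and Vafa [GPV] and Gukov, Pei, Putrov and Vafa [GPPV] proposed a way to categorify the Witten–Reshetikhin–Turaev (WRT) invariants of closed 3-manifolds. The invariants should be radial limits of integer $q$-series, the homological blocks $\hat Z$, and these series should be graded Euler characteristics of a homology of BPS states. Park [P] defined $\hat Z^G$ in higher rank for negative definite plumbings. He asked what happens when the orientation is reversed [P, Question 2.8], and what the homology is [P, Question 4.3].

Most progress since then concerns the series. Radial limits were established by Murakami for ${\rm SU}(2)$ [Mu] and by Murakami and Terashima for Seifert homology spheres in higher rank [MT]. Reversed orientations have been studied in rank one through mock modular forms [CCFGH, CFS, J]. Akhmechet, Johnson and Krushkal combined $\hat Z$ with lattice cohomology [AJK].

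The homology is expected to come from gauge theory on a 4-manifold with Nahm pole boundary conditions [W]. For algebraic links in $S^3$ there is a model in algebraic geometry. Oblomkov and Shende conjectured, and Maulik proved, that Hilbert schemes of a plane curve singularity compute the HOMFLY-PT polynomial of its link [OS, Mau]. Their weight polynomials conjecturally compute HOMFLY-PT homology [ORS].

In this paper we construct such a model for closed 3-manifolds and $G={\rm SU}(N)$. A negative definite plumbed manifold $Y$ bounds a resolution $X$ of a surface singularity, and we count chains of ideal sheaves on $X$.

### Summary of the paper

In Section 2 we define projective varieties $\mathcal M_\kappa(X)$, indexed by an instanton number $\kappa$. Theorem 2.4 shows that, for the minimal good resolution, their homeomorphism types depend only on $Y$. This gives a bigraded invariant $\mathcal H^{j,\kappa}_N(Y)=H^j(\mathcal M_\kappa)$.

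In Section 3 we prove that a blow-up multiplies the generating series of weight polynomials by a universal factor (Theorem 3.1). Removing these factors gives a series $\check Z(Y;q,t)$ that can be computed on any resolution.

In Section 4 we solve the blow-up equations. The result, Theorem 4.2, expresses $\check Z$ through the Macdonald $S$- and $T$-matrices of refined Chern–Simons theory [AS]. For $S^3$ the unnormalized series is $\prod_{j=1}^N(t^j;q)_\infty^{-1}$. Up to a change of variables, this is the Poincaré series predicted in [GPV] for the ${\rm U}(N)$ BPS homology of $S^3$.

In Section 5 we pass to Euler characteristics by setting $t=q$. Theorem 5.1 gives the colored $\mathfrak{sl}_N$ polynomials of algebraic links. Theorem 5.3 gives, for every $k\ge N$,
$$\lim_{q\to e^{2\pi i/k}}\check Z(Y;q,q)=|H_1(Y)|^{-(N-1)/2}\,\tau_k(-Y).$$
Proposition 5.4 shows that $\check Z$ is a regularization of Park's series with $q$ replaced by $q^{-1}$.

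Our answer to Park's questions has two limits. First, we categorify one series for the reversed orientation, in which the blocks are combined with theta functions. We do not categorify the individual $\hat Z_b(Y)$. Second, the blow-up formula is proved for weight polynomials and not for Betti numbers. Gauge theory serves only as motivation, and no proof depends on it.

### Notations and conventions

Fix $N\geq2$ and put $r=N-1$. Let $P=\mathbb Z^N/\mathbb Z(1,\dots,1)$ be the weight lattice, $Q$ the root lattice, $Q_+$ the set of sums of positive roots, and $W$ the Weyl group. Let $\rho=(N-1,\dots,1,0)$. Roots have $\|\alpha\|^2=2$. A dominant weight $\lambda\in P_+$ is written $\lambda_1\ge\dots\ge\lambda_N=0$.

The weight polynomial of a complex variety $M$ is
$$[M]=\sum_{j,m}(-1)^j\dim{\rm gr}^W_mH^j_c(M;\mathbb Q)\,u^m .$$
It is additive, multiplicative in Zariski locally trivial fibrations, and preserved by bijective morphisms. We put
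$$\mathbb L=u^2=[\mathbb C],\qquad q=\mathbb L\,t .$$
Series are expanded in increasing powers of $t$, and fractional powers are allowed. Setting $u=1$ gives Euler characteristics and $t=q$.

We write $\mathcal O=\mathbb C\{z_1,z_2\}$ and $\mathfrak m$ for its maximal ideal. Ideals $I\subset \mathcal O$ always have finite colength, denoted $|I|$.

For quantum invariants we refer to [BaK]. A positive twist acts on $V_\lambda$ by $q^{(\lambda,\lambda+2\rho)/2}$. The $\mathfrak{sl}_N$ invariant of a $0$-framed link with colors $\mu$ is $J_L(\mu;q)$, and the unknot has value $\dim_qV_\mu$. The ${\rm SU}(N)$ WRT invariant at level $k-N$ is $\tau_k$, with $\tau_k(S^3)=1$ and $q^s=e^{2\pi is/k}$.

## 2 The moduli spaces

### 2.1 Chains of ideal sheaves

Let $(X_0,o)$ be a germ of a normal complex surface whose link $Y$ is a rational homology sphere. We allow $X_0=\mathbb C^2$. Let $X\to X_0$ be a resolution, $K$ its canonical class and $E$ the fiber over $o$. Let $E_v$, $v\in V$, be the irreducible curves in $E$, and let $B$ be their negative definite intersection matrix. If $X=\mathbb C^2$, then $E$ is a point and $V$ is empty.

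The resolution is *good* if $E$ has simple normal crossings. Then each $E_v$ is a $\mathbb P^1$, the dual graph $\Gamma$ is a tree, and $Y$ is the plumbed manifold $Y(\Gamma)$. By Grauert's criterion every negative definite tree occurs.

For divisors that need not be compact, put
$$D\cdot D'=\sum_{v,w}(B^{-1})_{vw}\deg(D|_{E_v})\deg(D'|_{E_w}).$$
This is the usual intersection number when one divisor is compact. We extend it to $P\otimes{\rm Div}(X)$ using the inner product on $P$.

A *colored divisor* is a finite sum $D=\sum_a\lambda_aA_a$ of distinct irreducible curves with colors $\lambda_a\in P_+$. It defines divisors $D_j=\sum_a\lambda_{a,j}A_a$ with $D_1\ge\dots\ge D_N=0$.

**Definition 2.1.** The nested Hilbert scheme $\mathcal N_n(D)$ is the variety of tuples $(Z_1,\dots,Z_N)$ of finite subschemes of $X$, supported on $E$ and of total length $n$, such that
$$I_{Z_1}(-D_1)\subset I_{Z_2}(-D_2)\subset\dots\subset I_{Z_N}.$$

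All the $Z_j$ lie in a finite thickening of $E$, which is a projective scheme, and the inclusions are closed conditions. So $\mathcal N_n(D)$ is projective.

**Definition 2.2.** Fix a colored divisor $C=\sum_i\mu_iC_i$ on $X_0$, possibly zero, and use the same letters for its strict transform. For $\lambda\in P_+^V$ put
$$D_\lambda=C+\sum_v\lambda_vE_v,\qquad \kappa(\lambda,n)=n-\tfrac12D_\lambda^2+\rho K\cdot D_\lambda .$$
Define
$$\mathcal M_\kappa(X,C)=\bigsqcup_{\kappa(\lambda,n)=\kappa}\mathcal N_n(D_\lambda),\qquad 
Z(X,C)=\sum_{\lambda,n}[\mathcal N_n(D_\lambda)]\,\mathbb L^{-D_\lambda^2/2}\,t^{\kappa(\lambda,n)} .$$
We omit $C$ when it is zero.

Since $B$ is negative definite, only finitely many $(\lambda,n)$ have $\kappa$ below a given bound. At $t=q$ the series is $\sum_\kappa\chi(\mathcal M_\kappa)q^\kappa$.

To motivate the definition, consider the sheaf $\mathcal E=\bigoplus_jI_{Z_j}(-D_j)\otimes K^{1-j}$. The inclusions form a Higgs field $\mathcal E\to\mathcal E\otimes K$, as on the monopole branch of Vafa–Witten theory [TT, GT]. This field is regular nilpotent away from $E\cup C$, which imitates a Nahm pole. The number $\kappa$ is the instanton number $c_2-\frac{N-1}{2N}c_1^2$ of $\mathcal E$, minus that of $\bigoplus_jK^{1-j}$.

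### 2.2 Factorization

For a locally closed $\Omega\subset E$, let $F_\Omega(D)=\sum_n[\mathcal N_n(D)_\Omega]\,t^n$, where the subscript means that all $Z_j$ are supported in $\Omega$. The basic local series is
$$T_{\lambda\mu}=F_{\{0\}}\big(\lambda\{z_1=0\}+\mu\{z_2=0\}\big)\qquad\text{on }\mathbb C^2 .$$
In particular $T_{00}=Z(\mathbb C^2)$.

Every $F\in1+t\mathbb Z[u][[t]]$ is uniquely a product $\prod(1-u^at^b)^{c_{ab}}$. For a polynomial $e=\sum e_mu^m$, put
$$F^{e}=\prod_{a,b,m}(1-u^{a+m}t^b)^{c_{ab}e_m}.$$
Modulo $t^n$, the series $F^e$ depends only on $F$ modulo $t^n$.

**Lemma 2.3.** *We have $F_{\Omega\sqcup\Omega'}=F_\Omega F_{\Omega'}$. If $\Omega\subset E_v$ is Zariski open and consists of smooth points of $E\cup C$, then $F_\Omega(D_\lambda)=T_{\lambda_v0}^{[\Omega]}$.*

*Proof.* The nesting condition is local, which gives the first claim. Zariski locally on $\Omega$, a finite thickening of $E$ has étale coordinates in which $E_v$ is an axis. They trivialize the family of spaces of chains supported at one point. Hence $\bigsqcup_n\mathcal N_n(D_\lambda)_\Omega$ is piecewise isomorphic to the space of finite subsets of $\Omega$ with each point labeled by a nontrivial chain at the origin. By [GLM], the weight series of such a labeled configuration space is the stated power. ∎

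### 2.3 Topological invariance

**Theorem 2.4.** *Let $X$ be the minimal good resolution. The homeomorphism type of $\mathcal M_\kappa(X)$ depends only on the oriented manifold $Y$. In particular*
$$\mathcal H_N^{j,\kappa}(Y):=H^j(\mathcal M_\kappa(X);\mathbb Z)$$
*is an invariant of $Y$, finitely generated for each $\kappa$, with graded Euler characteristic $Z(X)|_{t=q}$.*

*Proof.* By Neumann [Ne], $Y$ determines the weighted graph $\Gamma$.

Consider a holomorphic family of pairs $(X,E)$ with normal crossings and graph $\Gamma$. It is analytically trivial near each point of $E$. So the family of varieties $\mathcal N_n(D_\lambda)$ is proper over the base and is an analytic product near each of its points. The strata of its canonical Whitney stratification therefore submerse onto the base. By Thom's first isotopy lemma the family is a topological fiber bundle.

It remains to join any two pairs with graph $\Gamma$ by such families (compare [La]). Mark the nodes of $E$, or one point if there are none. Cover a neighborhood of $E$ by disjoint bidiscs at the marked points and by products $\Omega_v\times\Delta$. Here $\Omega_v\subset E_v$ is the complement of small discs about the marked points; it is Stein, so it has a product neighborhood. There are no triple overlaps.

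Choose coordinates on the bidiscs that restrict to Möbius coordinates on the curves. Over each annular overlap the transition map is then
$$(z_1,z_2)\mapsto\big(z_1+z_2\,a(z_1,z_2),\ z_1^{d}z_2\,e^{b(z_1,z_2)}\big).$$
The sum of the integers $d$ along $E_v$ is fixed by $B_{vv}$. Subject to this constraint we can prescribe them, by multiplying the fiber coordinate over $\Omega_v$ by a rational function.

Now scale all the functions $a,b$ to zero, shrinking $\Delta$ as needed. The resulting surface depends only on the marked points and the Möbius coordinates, and these range over a connected manifold. ∎

## 3 The blow-up formula

### 3.1 Statement

Put
$$\beta=\frac1{(q;q)_\infty^N}\sum_{l\in P}q^{\|l\|^2/2}\,t^{-(l,\rho)} .$$
The lowest power of $t$ comes from $l=\rho$ alone, so $\beta$ is invertible.

**Theorem 3.1.** *Let $p\colon\tilde X\to X$ be the blow-up of any point of $E$. Then $Z(\tilde X,C)=\beta\,Z(X,C)$.*

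No normal crossing assumption is made. Any two resolutions have a common iterated blow-up, so the following series does not depend on $X$.

**Definition 3.2.** $\displaystyle \check Z(X_0,C;q,t)=\frac{Z(X,C)}{T_{00}\,\beta^{|V|}}$.

The theorem follows from a local statement. Let $D$ be a colored divisor at $0\in\mathbb C^2$, and let $p$ be the blow-up of $0$, with exceptional curve $\Sigma$. For $l\in P$ put $\tilde F_l=F_\Sigma(p^*D+l\Sigma)$. Put $\tilde F_l=0$ if the resulting color of $\Sigma$ is not dominant.

**Proposition 3.3.** *For each coset $c\in P/Q$,*
$$\sum_{l\in c}q^{\|l\|^2/2}t^{-(l,\rho)}\,\tilde F_l=\frac{F_{\{0\}}(D)}{(q;q)_\infty^N}\sum_{l\in c}q^{\|l\|^2/2}t^{-(l,\rho)} .\tag{3.1}$$

*Proof of Theorem 3.1.* The colored divisors on $\tilde X$ are the $p^*D_\lambda+l\Sigma$. We have $K_{\tilde X}=p^*K+\Sigma$ and $\Sigma^2=-1$, and $\Sigma$ is orthogonal to all pullbacks. So the monomial attached to $D_\lambda$ in Definition 2.2 is multiplied by $q^{\|l\|^2/2}t^{-(l,\rho)}$. By Lemma 2.3, the factor coming from the rest of $E$ is unchanged. Sum (3.1) over $c$ and then over $\lambda$. ∎

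### 3.2 Pairs of ideals

Call $(I,I')$ a *pair of type $(k,n)$* if
$$\mathfrak mI\subset I'\subset I,\qquad\dim I/I'=k,\qquad|I|=\tbinom k2+n .$$

Let $m=\dim I/\mathfrak mI$. By the Hilbert–Burch theorem there is an exact sequence
$$0\to\mathcal O^{m-1}\to\mathcal O^m\to I\to0\tag{3.2}$$
whose matrix has entries in $\mathfrak m$ and whose maximal minors generate $I$. Consequently
$$I\subset\mathfrak m^{m-1},\qquad\dim(I:\mathfrak m)/I=m-1 .\tag{3.3}$$

**Lemma 3.4.** *Every pair has $n\ge0$. For fixed $n$ and large $k$, the map*
$$Z\mapsto\big(p_*I_Z(-(k-1)\Sigma),\ p_*I_Z(-k\Sigma)\big)$$
*is a bijective morphism from subschemes of length $n$ supported on $\Sigma$ to pairs of type $(k,n)$. The two sheaves are generated by their direct images.*

*Proof.* Since $k\le m$, we have $I\subset\mathfrak m^{k-1}$, and so $n\geq0$.

The subschemes $Z$ form a bounded family. By Serre's theorem, for large $d$ each $I_Z(-d\Sigma)$ is generated by its direct image and has $R^1p_*=0$. The direct image then has colength $n$ in $\mathfrak m^d$. So the map is a well defined injective morphism.

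Conversely, take a pair with $n<k$. Then $|I|<|\mathfrak m^k|$, so $I\not\subset\mathfrak m^k$. By (3.3), $m=k$, and therefore $I'=\mathfrak mI$. Also $I\mathcal O_{\tilde X}=I_Z(-(k-1)\Sigma)$ for a finite subscheme $Z$ supported on $\Sigma$.

Pull back the matrix in (3.2) and divide it by the equation of $\Sigma$. Its maximal minors generate $I_Z$, so Hilbert–Burch gives an exact sequence
$$0\to\mathcal O(\Sigma)^{k-1}\to\mathcal O^k\to I_Z(-(k-1)\Sigma)\to0 .$$
Both $\mathcal O$ and $\mathcal O(\Sigma)$ have direct image $\mathcal O$ and $R^1p_*=0$. Hence the last sheaf has direct image $I$ and $R^1p_*=0$. It follows that $Z$ has length $n$. Since $I$ determines $I'$, the subscheme $Z$ maps to the given pair. ∎

Let $f_j\in\mathcal O$ be an equation of $D_j-D_{j+1}$. The series $F_{\{0\}}(D)$ counts tuples of ideals with $f_jI_j\subset I_{j+1}$.

For $k\in\mathbb Z_{\ge0}^N$, let $\mathcal P_{k,n}$ be the variety of $N$-tuples of pairs $(I_j,I_j')$, of types $(k_j,n_j)$ with $\sum n_j=n$, such that
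$$f_jI_j'\subset I_{j+1}\qquad(1\le j<N).\tag{3.4}$$
Put $G_k=\sum_n[\mathcal P_{k,n}]\,t^n$. For a variable $y$, put $y_j=\mathbb L^{N-j}y$.

**Lemma 3.5.** $\displaystyle\sum_kG_k\prod_{j=1}^Nq^{\binom{k_j}2}y_j^{k_j}=F_{\{0\}}(D)\prod_{j=1}^N(-y_j;q)_\infty$.

*Proof.* Call the left side $G(y)$. It counts tuples of pairs with weight $\prod_jt^{|I_j|}\mathbb L^{\binom{k_j}2}y_j^{k_j}$. We evaluate it in two ways.

Let $\mathcal S$ be the space of tuples $J=(J_1,\dots,J_N)$ with $\mathfrak mf_jJ_j\subset J_{j+1}$. By (3.4), both $(I_j)$ and $(I'_j)$ belong to $\mathcal S$. Stratify $\mathcal S$ by the colengths $|J_j|$ and by the numbers
$$m_j=\dim J_j/\mathfrak mJ_j,\qquad s_j=\dim(J_{j+1}+f_jJ_j)/J_{j+1},\qquad s_0=s_N=0 .$$
Write $\int_{\mathcal S}$ for the sum over strata, each weighted by its weight polynomial times $t^{\sum|J_j|}$. The $q$-binomial theorem gives
$$\Phi(s,m;y):=\sum_a[{\rm Gr}(a,m-s)]\,\mathbb L^{\binom{s+a}2}y^{s+a}=\frac{\mathbb L^{\binom s2}y^s}{(-y;\mathbb L)_s}\,(-y;\mathbb L)_m .$$

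First fix $(I_j)=J$. Then $I_j'$ is any linear subspace between $\mathfrak mJ_j$ and the kernel of $f_j\colon J_j\to\mathcal O/J_{j+1}$, where for $j=N$ the kernel means all of $J_N$. Every such subspace is an ideal, and the kernel has codimension $s_j$. The choices are independent and form Grassmann bundles over each stratum. Thus
$$G(y)=\int_{\mathcal S}\ \prod_j\Phi(s_j,m_j;y_j).$$

Next fix $(I'_j)=J$. Then $I_j$ is any linear subspace between $J_j+f_{j-1}J_{j-1}$ and $(J_j:\mathfrak m)$, where the lower space is $J_1$ for $j=1$. Modulo $J_j$ these two spaces have dimensions $s_{j-1}$ and $m_j-1$, by (3.3). Since $t^{|I_j|}q^{k_j}=t^{|I_j'|}\mathbb L^{k_j}$, we get
$$G(qy)=\int_{\mathcal S}\ \prod_j\Phi(s_{j-1},m_j-1;\mathbb Ly_j).$$

Because $\mathbb Ly_j=y_{j-1}$, the factors involving the $s_j$ agree in the two integrands. The remaining factors are related by $(-y_j;\mathbb L)_{m_j}=(1+y_j)(-\mathbb Ly_j;\mathbb L)_{m_j-1}$. Therefore
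$$G(y)=G(qy)\prod_j(1+y_j).$$
Iterating gives $G(y)=G(0)\prod_j(-y_j;q)_\infty$. Finally $G(0)=F_{\{0\}}(D)$, since $k=0$ means $I_j'=I_j$. ∎

*Proof of Proposition 3.3.* For $k$ with $\sum k_j=h$, put $l=k+\rho\in P$. Up to a monomial that depends only on $h$,
$$\prod_jq^{\binom{k_j}2}\mathbb L^{(N-j)k_j}\quad\text{equals}\quad q^{\|l\|^2/2}t^{-(l,\rho)} .$$
Take the coefficient of $y^h$ in Lemma 3.5, using Euler's expansion of $(-y_j;q)_\infty$:
$$\sum_{\sum k_j=h}q^{\|l\|^2/2}t^{-(l,\rho)}G_k=F_{\{0\}}(D)\sum_{\sum k_j=h}\frac{q^{\|l\|^2/2}t^{-(l,\rho)}}{\prod_j(q;q)_{k_j}} .$$

Let $h\to\infty$ in a residue class modulo $N$. The weights $l$ exhaust a coset of $Q$, and every coset arises. For fixed $l$, all $k_j$ tend to infinity. By Lemma 3.4, for fixed $n$ condition (3.4) eventually becomes
$$f_j\,I_{Z_j}(-k_j\Sigma)\subset I_{Z_{j+1}}(-(k_{j+1}-1)\Sigma).$$
Since $l_j-l_{j+1}=k_j-k_{j+1}+1$, this is the nesting condition for $p^*D+l\Sigma$. It has no solutions if the color of $\Sigma$ is not dominant. Thus $G_k\to\tilde F_l$.

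Each $G_k$ is a power series in $t$, and the order of its prefactor tends to infinity with $l$. So the limit may be taken term by term, which gives (3.1). ∎

## 4 Macdonald polynomials and plumbings

### 4.1 Review of Macdonald polynomials

Regard the Macdonald polynomial $P_\lambda(x;q,t)$ as a combination of the $x^\nu$, $\nu\in P$. At the point $q^{-\mu}t^{-\rho}$, the monomial $x^\nu$ takes the value $q^{-(\nu,\mu)}t^{-(\nu,\rho)}$. Put
$$S_{\lambda\mu}=P_\lambda(q^{-\mu}t^{-\rho})P_\mu(t^{-\rho}),\qquad\gamma_\lambda=q^{\|\lambda\|^2/2}t^{(\lambda,\rho)},\qquad\vartheta(x)=\sum_{\nu\in P}q^{\|\nu\|^2/2}x^\nu .$$
Let $\langle\cdot\rangle$ be the constant term against Macdonald's weight, normalized by $\langle1\rangle=1$. We use four facts.

- **(M1)** $P_\lambda=\sum_{\eta\in Q_+}c_{\lambda\eta}x^{\lambda-\eta}$, with $c_{\lambda0}=1$ and $c_{\lambda\eta}\in\mathbb Z[[q,t]]$.
- **(M2)** $S_{\lambda\mu}=S_{\mu\lambda}$, and
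$$t^{(\lambda,\rho)}S_{\lambda0}=\prod_{i<j}\frac{(t^{j-i+1};q)_{\lambda_i-\lambda_j}}{(t^{j-i};q)_{\lambda_i-\lambda_j}} .$$
- **(M3)** $\langle P_\lambda(x)P_\nu(x^{-1})\rangle=\delta_{\lambda\nu}\,g_\lambda$, where
$$g_\lambda=\prod_{i<j}\frac{(t^{j-i+1};q)_{\lambda_i-\lambda_j}\,(qt^{j-i-1};q)_{\lambda_i-\lambda_j}}{(t^{j-i};q)_{\lambda_i-\lambda_j}\,(qt^{j-i};q)_{\lambda_i-\lambda_j}} .$$
- **(M4)** $\displaystyle\langle\vartheta(x)P_\lambda(x)P_\nu(x^{-1})\rangle=\gamma_\lambda\gamma_\nu S_{\lambda\nu}\prod_{j=1}^N\frac{(q;q)_\infty}{(qt^{j-1};q)_\infty}$.

The first three are in [Mac, Chapter VI, §§6, 7, 9]. The fourth is Cherednik's Macdonald–Mehta identity [Ch]; see also [EK].

### 4.2 The local series

**Theorem 4.1.** *For all dominant $\lambda,\mu$,*
$$T_{\lambda\mu}=q^{(\lambda,\mu)}\,t^{(\lambda+\mu,\rho)}\,S_{\lambda\mu}\prod_{j=1}^N\frac1{(t^j;q)_\infty}.$$

*Proof.* Call the right side $T'_{\lambda\mu}$. By (M1) and (M2) it is symmetric and lies in $1+t\mathbb Z[\mathbb L][[t]]$. We show that $T$ and $T'$ satisfy the same equations, and that these determine them.

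*Step 1: the equations for $T$.* Apply Proposition 3.3 to the two colored axes. The curve $\Sigma$ has color $\nu=\lambda+\mu+l$, and it consists of two crossing points and a copy of $\mathbb C^*$. By Lemma 2.3,
$$\sum_{l\in c}q^{\|l\|^2/2}t^{-(l,\rho)}\,T_{\lambda\nu}T_{\nu\mu}T_{\nu0}^{\mathbb L-1}=\frac{T_{\lambda\mu}}{(q;q)^N_\infty}\sum_{l\in c}q^{\|l\|^2/2}t^{-(l,\rho)} .\tag{4.1}$$
Only dominant $\nu$ occur on the left.

*Step 2: the equations for $T'$.* Raising to the power $\mathbb L$ turns a factor $(t^a;q)_m$ into $(qt^{a-1};q)_m$. By (M2) and (M3),
$$(T'_{00})^{\mathbb L}=\prod_j(qt^{j-1};q)_\infty^{-1},\qquad(T'_{\nu0}/T'_{00})^{\mathbb L-1}=g_\nu^{-1}.\tag{4.2}$$
So (M4) says that the orthogonal expansion of $\vartheta P_\lambda$ is
$$\vartheta(x)P_\lambda(x)=(q;q)_\infty^N\sum_{\nu\in P_+}q^{\|\nu-\lambda\|^2/2}\,T'_{\lambda\nu}\,(T'_{\nu0})^{\mathbb L-1}P_\nu(x).$$

Keep the monomials with exponent in $\lambda+\mu+c$, and substitute $x=q^{-\mu}t^{-\rho}$. This is allowed by (M1) and the quadratic exponent. The relevant part of $\vartheta$ becomes $\gamma_\mu^{-1}\sum_{l\in c}q^{\|l\|^2/2}t^{-(l,\rho)}$. Now multiply by $T'_{\mu0}$, and use on both sides the identity
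$$P_\nu(q^{-\mu}t^{-\rho})\,T'_{\mu0}=q^{-(\nu,\mu)}t^{-(\nu,\rho)}\,T'_{\nu\mu}.$$
After cancelling $\gamma_\mu^{-1}q^{-(\lambda,\mu)}t^{-(\lambda,\rho)}$, we obtain (4.1) for $T'$.

*Step 3: large colors.* The *depth* of $\mu$ is $\min_i(\mu_i-\mu_{i+1})$. Suppose it is at least $n$. Then each $f_j$ lies in $\mathfrak m^n$, and hence in every ideal of colength at most $n$. So the nesting condition is empty in total colength at most $n$. The punctual Hilbert schemes have weight series $(t;q)_\infty^{-1}$ [ES], and therefore
$$T_{\lambda\mu}\equiv(t;q)_\infty^{-N}\pmod{t^{n+1}} .$$

The same congruence holds for $T'_{\lambda\mu}$. Indeed, by (M1),
$$q^{(\lambda,\mu)}t^{(\lambda,\rho)}P_\lambda(q^{-\mu}t^{-\rho})=\sum_\eta c_{\lambda\eta}q^{(\eta,\mu)}t^{(\eta,\rho)}\equiv1\pmod{t^{n+1}}.$$
To the same order, the Pochhammer symbols in (M2) for $\mu$ may be replaced by infinite ones. Their product then telescopes to $\prod_j(t^j;q)_\infty/(t;q)_\infty$.

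*Step 4: uniqueness.* Assume $T\equiv T'$ modulo $t^n$ for all pairs of colors. Take $c=\rho+Q$ in (4.1), write $l=\rho+\eta$, and divide by the weight of $l=\rho$. The weights become $q^{\|\eta\|^2/2}\mathbb L^{(\eta,\rho)}$, which are divisible by $t$ unless $\eta=0$.

So the congruence modulo $t^{n+1}$ for $(\lambda,\mu)$ follows from the congruences for $(\lambda,\nu)$, $(\nu,\mu)$ and $(\nu,0)$, where $\nu=\lambda+\mu+\rho$. This $\nu$ has greater depth than both $\lambda$ and $\mu$. Downward induction on the larger of the two depths, starting from Step 3, gives $T\equiv T'$ modulo $t^{n+1}$. Induction on $n$ finishes the proof. ∎

### 4.3 The plumbing formula

Choose a good resolution with $V\neq\emptyset$ on which the $C_i$ meet $E$ transversally at distinct smooth points. Record $C_i$ as an arrow at the vertex $v(i)$ that it meets, and count arrows in $\deg v$. Put
$$R=\sum_{\lambda\in P_+^V}\ \prod_{v\in V}\frac{\gamma_{\lambda_v}^{-B_{vv}}\,S_{\lambda_v0}^{\,2-\deg v}}{g_{\lambda_v}}\prod_{\text{edges }vw}S_{\lambda_v\lambda_w}\prod_iS_{\lambda_{v(i)}\mu_i},\qquad U=\sum_{\lambda\in P_+}\frac{\gamma_\lambda S_{\lambda0}^2}{g_\lambda},$$
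and $\phi_C=q^{-C^2/2}\,t^{\rho K\cdot C+\sum_i(\mu_i,\rho)}$.

**Theorem 4.2.** *We have $Z(X,C)=\phi_C\,T_{00}^{1+|V|\mathbb L}\,R$, and*
$$\check Z(X_0,C;q,t)=\phi_C\,R/U^{|V|}.$$

*Proof.* Divide $E$ into the singular points of $E\cup C$ and the remaining open parts of the $E_v$. Lemma 2.3 gives
$$F_E(D_\lambda)=\prod_vT_{\lambda_v0}^{\mathbb L-1}\,T_{\lambda_v0}^{2-\deg v}\prod_{vw}T_{\lambda_v\lambda_w}\prod_iT_{\lambda_{v(i)}\mu_i}.$$
Insert Theorem 4.1 and (4.2), and multiply by $q^{-D_\lambda^2/2}t^{\rho K\cdot D_\lambda}$.

The powers of $q$ from Theorem 4.1 cancel the mixed terms of $-D_\lambda^2/2$ that involve $\lambda$. This leaves the exponent $-\frac12C^2-\frac12\sum_vB_{vv}\|\lambda_v\|^2$.

The powers of $t$ from Theorem 4.1 add up to $2\sum_v(\lambda_v,\rho)+\sum_i(\mu_i,\rho)$. Together with $K\cdot E_v=-B_{vv}-2$, this gives the first formula.

For the blow-up of $\mathbb C^2$, the first formula and Theorem 3.1 give $\beta=T_{00}^{\mathbb L}U$. The second formula follows. ∎

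**Corollary 4.3.** *The series $\check Z(X_0;q,t)$ is a topological invariant $\check Z(Y;q,t)$ of $Y$. For a colored plane curve germ $C$, each $[\mathcal N_n(C)]$ is a polynomial in $\mathbb L$ that depends only on the colored embedded resolution graph.*

**Example 4.4.** For $Y=S^3$ and $N=2$, the spaces $\mathcal M_0$ and $\mathcal M_1$ are points, $\mathcal M_2=\mathbb P^1\sqcup{\rm pt}$, and $\mathcal M_3={\rm Hilb}^3_0\sqcup\mathbb P^1$. This agrees with
$$\frac1{(t;q)_\infty(t^2;q)_\infty}=1+t+(\mathbb L+2)t^2+(\mathbb L^2+2\mathbb L+2)t^3+\cdots .$$

## 5 Quantum invariants

In this section $t=q$. Then $P_\lambda$ is the character of $V_\lambda$ and $g_\lambda=1$. Moreover $\gamma_\lambda$ is the twist, $S_{\lambda0}=\dim_qV_\lambda$, and $S_{\lambda\mu}$ is the invariant of the negative Hopf link.

Let $L\subset Y$ be the link of $C$. The pair $(Y,L)$ is presented by the plumbing link of $\Gamma$ with one $0$-framed meridian for each arrow. This diagram is a connected sum of Hopf links. Hence the summand of $R$ is $\prod_v\dim_qV_{\lambda_v}$ times the framed invariant of the *mirror* diagram, which presents $(-Y,L)$.

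### 5.1 Algebraic links

**Theorem 5.1.** *Let $C=\sum\mu_iC_i$ be a colored plane curve germ with link $L=\bigcup L_i$, and let $\delta_i$ be the delta invariant of $C_i$. Then*
$$\sum_n\chi(\mathcal N_n(C))\,q^n=\frac{q^{d}\,J_L(\mu;q^{-1})}{\prod_{j=1}^N(q^j;q)_\infty},$$
*where*
$$d=\sum_i(1-2\delta_i)(\mu_i,\rho)+\sum_{i<j}{\rm lk}(L_i,L_j)(\mu_i,\mu_j).$$

*Proof.* By Theorems 3.1 and 4.2, the left side is $T_{00}\phi_CR/U^{|V|}$, computed on an embedded resolution. Equation (4.1) with $\lambda=0$, summed over $c$, reads
$$\sum_\nu\gamma_\nu S_{\nu0}S_{\nu\mu}=U\,\gamma_\mu^{-1}S_{\mu0}.$$
So summing over the color of a $(+1)$-framed unknot blows it down and multiplies the result by $U$.

Apply this to the exceptional curves in the reverse order of their creation. At each stage the remaining ones still form a plumbing tree, so the next component is again an unknot. We end with the mirror of $L$.

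In the pairing of Section 2.1, the component $L_i$ has acquired the framing $-C_i^2$, and ${\rm lk}(L_i,L_j)=-C_i\cdot C_j$. Thus
$$R/U^{|V|}=J_L(\mu;q^{-1})\prod_i\gamma_{\mu_i}^{C_i^2}.$$
Let $m_p$ be the multiplicities of $C_i$ at the blown-up points. Then $C_i^2=-\sum m_p^2$ and $K\cdot C_i=\sum m_p$, so $C_i^2+K\cdot C_i=-2\delta_i$. This gives $\phi_C\prod_i\gamma_{\mu_i}^{C_i^2}=q^d$. ∎

**Example 5.2.** Take $N=2$, the cusp $f=z_2^2-z_1^3$ and the fundamental color. The pairs of ideals with $fI_1\subset I_2$ are counted by
$$\frac{(1+q)(1+q^2-q^3)}{(q;q)_\infty(q^2;q)_\infty}=\frac1{(q;q)_\infty^2}-q^3-3q^4-6q^5-\cdots .$$
Up to a power of $q$, the factor $1+q^2-q^3$ is the Jones polynomial of a trefoil.

### 5.2 WRT invariants

**Theorem 5.3.** *The series $R$ and $U$ converge for $0<|q|<1$. Let $k\ge N$, and put $\zeta^s=e^{2\pi is/k}$ and $q^s=\zeta^se^{-\epsilon s}$. If the colors $\mu_i$ have level at most $k-N$, then*
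$$\lim_{\epsilon\to0^+}\phi_C^{-1}\,\check Z(X_0,C;q,q)=|H_1(Y)|^{-r/2}\,\tau_k(-Y,L;\mu).$$

*Proof.* Root the tree, treat arrows as children, and put $a_v=-B_{vv}$. For the arrow $C_i$ put $\psi(x)=P_{\mu_i}(x^{-1})$. For a vertex put
$$\psi_v(x)=\sum_{\lambda\in P_+}P_\lambda(x^{-1})\,\gamma_\lambda^{a_v}S_{\lambda0}\prod_{w\text{ child of }v}\psi_w(q^{\lambda+\rho}).\tag{5.1}$$
Then $R=\psi_{\rm root}(q^\rho)$.

We have $|P_\lambda(q^{-\lambda'-\rho})|\le|q|^{-(\lambda,\lambda'+\rho)}\dim V_\lambda$, and $-B$ is positive definite on each subtree. So all these sums converge absolutely, and $\psi_v$ is a $W$-invariant holomorphic function on the torus.

Let $A(x)=\sum_{s\in W}{\rm sgn}(s)x^{-s\rho}$. Weyl's character formula turns (5.1) into
$$A(x)\psi_v(x)=\frac{q^{-a_v\|\rho\|^2/2}}{A(q^\rho)}\sum_{\nu\in P}x^{-\nu}\,q^{a_v\|\nu\|^2/2}A(q^\nu)\prod_w\psi_w(q^\nu).\tag{5.2}$$
Note that $A(\zeta^\rho)\ne0$, because $k\geq N$.

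Let $n_v$ be the number of vertices in the subtree at $v$, and put $b_v=a_v-\sum_w1/b_w$. For arrows put $n=0$ and $1/b=0$. The $b_v$ are the pivots of $-B$, so they are positive and their product is $|H_1(Y)|$.

For $\sigma\in P$ and $y\in P\otimes\mathbb R$, let $\zeta^\sigma e^y$ be the point where $x^\nu=\zeta^{(\nu,\sigma)}e^{(\nu,y)}$. It depends on $\sigma$ only modulo $kQ$, and $q^\nu=\zeta^\nu e^{-\epsilon\nu}$. We claim that
$$\psi_v(\zeta^\sigma e^y)=\epsilon^{-rn_v/2}\,e^{\|y\|^2/(2b_v\epsilon)}\,f_{v,\sigma}(y,\epsilon),\qquad f_{v,\sigma}\in\mathcal A,$$
where $\mathcal A$ is the algebra defined in Appendix A.

The claim is clear for arrows. Assume it for the children of $v$, and split the sum (5.2) into cosets of $kQ$. On each coset the powers of $\zeta$ are constant, and the Gaussian exponent is
$$-(\nu,y)-\frac{\epsilon b_v}2\|\nu\|^2=\frac{\|y\|^2}{2b_v\epsilon}-\frac{b_v}{2\epsilon}\Big\|\epsilon\nu+\frac y{b_v}\Big\|^2 .$$
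The remaining factor is an element of $\mathcal A$ evaluated at $-\epsilon\nu$. Lemma A.1(a) shows that $A(\zeta^\sigma e^y)f_{v,\sigma}\in\mathcal A$. Since $\psi_v$ is holomorphic, Lemma A.1(b) proves the claim.

At $y=0$ and $\epsilon\to0$, Lemma A.1(a) also gives
$$A(\zeta^\sigma)f_{v,\sigma}(0,0)=c_k\,b_v^{-r/2}\,\frac{\zeta^{-a_v\|\rho\|^2/2}}{A(\zeta^\rho)}\sum_{\nu\in P/kQ}\zeta^{a_v\|\nu\|^2/2-(\nu,\sigma)}A(\zeta^\nu)\prod_wf_{w,\nu}(0,0).$$
Terms with $A(\zeta^\nu)=0$ drop out. The other $\nu$ form free $W$-orbits, represented by $\lambda+\rho$ with $\lambda$ of level at most $k-N$. So for $A(\zeta^\sigma)\neq0$ this is the recursion (5.1) at $q=\zeta$, restricted to those $\lambda$ and multiplied by $c_kb_v^{-r/2}$.

Write $R_k$ and $U_k$ for the sums restricted in this way. We have shown that
$$\epsilon^{r|V|/2}R\to c_k^{|V|}\,|H_1(Y)|^{-r/2}R_k,\qquad\epsilon^{r/2}U\to c_kU_k .$$
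The Gauss sum $U_k$ is nonzero. The mirror diagram has positive definite linking matrix, so $R_k/U_k^{|V|}$ is by definition $\tau_k(-Y,L;\mu)$ [BaK]. Theorem 4.2 completes the proof. ∎

### 5.3 Orientation reversal

Park's $\hat Z_b(Y;q)$ is obtained by expanding $\prod_vA(x_v)^{2-\deg v}$ and averaging over the choices of Weyl chambers. One then replaces $x^\ell$ by $q^{-(\ell,B^{-1}\ell)/2}$ for $\ell\in b+BQ^V$, and multiplies by $q^{-\Delta}$, where $\Delta=\frac12(3|V|+{\rm Tr}B)\|\rho\|^2$. Our series has the same integrand.

**Proposition 5.4.** *Let $P_{\rm reg}$ be the set of regular weights. Then*
$$N!\,A(q^\rho)\,\vartheta(1)^{|V|}\,\check Z(Y;q,q)=q^{\Delta}\sum_{\nu\in P_{\rm reg}^V}q^{-(\nu,B\nu)/2}\prod_vA(q^{\nu_v})^{2-\deg v}.\tag{5.3}$$
*If $\Gamma$ is linear, the right side equals*
$$\sum_b\Theta_b(q)\,\hat Z_b^{{\rm SU}(N)}(Y;q^{-1}),\qquad\Theta_b(q)=\sum_{\xi\in P^V-B^{-1}b}q^{-(\xi,B\xi)/2}.$$

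*Proof.* Write each $\nu_v$ as $s_v(\lambda_v+\rho)$ with $s_v\in W$. On a tree, the elements $s_v^{-1}s_w$ attached to the edges are independent. Summing over them produces a factor $A(q^\rho)S_{\lambda_v\lambda_w}$ for each edge, and the remaining choice gives $N!$. So the sum in (5.3) equals $N!\,A(q^\rho)^{|V|+1}q^{-{\rm Tr}B\,\|\rho\|^2/2}R$. From $\beta=T_{00}U$ we get $U=q^{-3\|\rho\|^2/2}\vartheta(1)/A(q^\rho)$. Together these give (5.3).

For a linear graph the integrand is a Laurent polynomial, and singular weights contribute zero by antisymmetry. So we may sum over all of $P^V$. Completing the square for a monomial $x^\ell$ gives $q^{(\ell,B^{-1}\ell)/2}\Theta_\ell(q)$. ∎

For a general graph, expand each factor in the chamber containing $\nu_v$ and complete the square in the same way. Then (5.3) consists of the terms of the divergent series $\hat Z_b(Y;q^{-1})$, each multiplied by a partial theta function. Regularizations of this kind appear in rank one in [CFS]. We do not claim that our series coincides with the mock theta functions proposed there.

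We close with two questions.

**Question 5.5.** Does Theorem 3.1 lift to an isomorphism of cohomology groups? Can a lattice vertex algebra be factored out of $\mathcal H_N(Y)$, leaving one homology for each label $b$?

**Question 5.6.** Appending $\mathcal O_X$ to a chain embeds the nested Hilbert schemes for $N$ in those for $N+1$. For algebraic links, how do the induced maps compare with the differentials relating $\mathfrak{sl}_N$ and HOMFLY-PT homology?

## A Gaussian sums

Let $\mathcal A$ be the algebra of functions $f(y,\epsilon)$ on $(P\otimes\mathbb R)\times(0,1]$ that are smooth in $y$ and satisfy the following condition. Each $y$-derivative is bounded by $Me^{M\|y\|}$ for some $M$ independent of $\epsilon$, and converges locally uniformly as $\epsilon\to0$. Write $f(y,0)$ for the limit, and put $c_k=(2\pi)^{r/2}/{\rm covol}(kQ)$.

**Lemma A.1.** *Let $f\in\mathcal A$, $b>0$ and $\sigma\in P$.*

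*(a) The function*
$$\epsilon^{r/2}\sum_{\nu\in\sigma+kQ}e^{-\frac b{2\epsilon}\|\epsilon\nu+y/b\|^2}f(-\epsilon\nu,\epsilon)$$
*lies in $\mathcal A$, and its limit is $c_k\,b^{-r/2}f(y/b,0)$.*

*(b) If $f(y,\epsilon)/A(\zeta^\sigma e^y)$ is smooth in $y$, then it lies in $\mathcal A$.*

*Proof.* (a) Apply Poisson summation and substitute $-\epsilon\nu=y/b+\sqrt\epsilon\,z$. Up to a constant phase, the term of a dual lattice vector $m$ is
$$\frac{e^{2\pi i(m,y)/(b\epsilon)}}{{\rm covol}(kQ)}\int e^{-b\|z\|^2/2}\,f\big(y/b+\sqrt\epsilon\,z,\epsilon\big)\,e^{2\pi i(m,z)/\sqrt\epsilon}\,dz .$$
The term $m=0$ lies in $\mathcal A$ and has the stated limit, by dominated convergence. For $m\ne0$, each $y$-derivative costs a factor $O(\|m\|/\epsilon)$, and each integration by parts in $z$ gains a factor $O(\sqrt\epsilon/\|m\|)$. After enough integrations by parts, any fixed derivative of the sum over $m\neq0$ is $O(\epsilon\,e^{M\|y\|})$.

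(b) By the Weyl denominator formula, $A(\zeta^\sigma e^y)$ is, up to sign, the product over positive roots of $2\sinh\big(\tfrac12(\alpha,y)+\pi i(\alpha,\sigma)/k\big)$. If $k\nmid(\alpha,\sigma)$, the reciprocal of this factor has bounded derivatives of all orders. Otherwise the same is true of $(\alpha,y)$ divided by the factor.

It therefore suffices to divide by linear forms, one at a time. If $f$ vanishes on $y_1=0$, then
$$f/y_1=\int_0^1(\partial_1f)(sy_1,y_2,\dots,y_r,\epsilon)\,ds,$$
and this lies in $\mathcal A$. ∎

## B Comparison with earlier work

The closest result is Maulik's theorem [Mau]. It treats Euler characteristics of stable pairs for links in $S^3$, and it also proceeds by blowing up. Our moduli spaces are different, depend on $N$, and apply to closed manifolds. We also determine their weight polynomials for arbitrary colors. Relations between such refined counts and Macdonald theory were conjectured for plane curves in [ORS, CP]. Point counts of compactified Jacobians were computed in [KT].

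Several ideas in the proofs come from earlier work.

- Counting pairs $\mathfrak mI\subset I'\subset I$ with a weight quadratic in $\dim I/I'$ is from [ORS].
- Comparing a surface with its blow-up through two Grassmann fibrations is the method of Nakajima and Yoshioka [NY2]. A factor of the form $\beta$ is familiar from their formula for moduli of stable sheaves. Toda [To] derived blow-up formulas from flops. The point added in Lemma 3.5 is the specialization $y_j=\mathbb L^{N-j}y$, which makes the comparison work for weight polynomials of the singular nested schemes.
- Determining a partition function from its blow-up equations is from [NY1].
- The stratification in Theorem 4.2 follows Bryan and Kool [BrK].

At $t=q$, Theorem 4.1 is a known formula for plane partitions with a pit [BFM]. The vacuum character $T_{00}|_{t=q}$ was obtained from Hilbert schemes of a thickened plane in [CCDS]. Feigin and Gukov [FG] proposed attaching vertex algebras to plumbed 4-manifolds by similar gluing rules. To our knowledge, Theorems 3.1, 4.1 and 4.2 for weight polynomials are new, as is the resulting realization of closed 3-manifold $q$-series by these moduli spaces.
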